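# Extension and regularization of quasi-plurisubharmonic functions on complex spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact reduced complex space with a Hermitian form $\omega$, and let $V\subset X$ be any analytic subset. We prove that every $\omega$-plurisubharmonic function on $V$ extends to an $\omega$-plurisubharmonic function on $X$ that is smooth off $V$. The proof also gives decreasing smooth regularization on every such space. In a big class on a manifold, we characterize the Kähler currents on $V$ that extend to Kähler currents. Finally, we prove the extension theorem on noncompact weakly pseudoconvex spaces.

## 1. Introduction

Write $dd^c=i\partial\bar\partial$, and abbreviate "plurisubharmonic" to "psh". Let $(X,\omega)$ be a compact Kähler manifold and $V\subset X$ an analytic subset. The extension problem of Coman, Guedj and Zeriahi (see [CGZ1], [DGZ]) asks whether every $\omega$-psh function on $V$ is the restriction of an $\omega$-psh function on $X$.

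### Previous results

The best results I know are the following.

* Coman–Guedj–Zeriahi gave a positive answer when $X$ is projective and $[\omega]$ is a Hodge class [CGZ1]. They later covered Kähler classes in the real Néron–Severi space [CGZ2].
* For arbitrary Kähler classes, Collins–Tosatti [CT] extended Kähler currents with analytic singularities from smooth $V$. Darvas–Reboulet–Witt Nyström–Xia–Zhang [DRWXZ] refined this by controlling the singularities of the extension.
* Ning–Wang–Zhou [NWZ], following work of Wang–Zhou, extended arbitrary Kähler currents from a smooth $V$ that is a holomorphic retract of a neighborhood.
* Decreasing smooth regularization of $\omega$-psh functions is known on compact manifolds [D1], [BK], and on projective varieties for the classes covered by [CGZ1], [CGZ2]. Cho–Choi [CC] obtained continuous approximation on normal compact Kähler spaces.

This account is from memory, and I cannot exclude recent preprints, particularly on the case where $X$ and $V$ are both smooth. The results below go beyond even a complete solution of that case.

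### New results

Complex spaces are reduced, Hausdorff and second countable, and analytic subsets are closed. No normality, irreducibility or pure-dimensionality is assumed. Definitions are recalled in §2.

**Theorem A.** *Let $X$ be a compact complex space with a Hermitian form $\omega$. Let $V\subset X$ be an analytic subset and $\varphi$ an $\omega$-psh function on $V$. Fix an open neighborhood $N$ of $V$ and a real number $C>\sup_V\varphi$. Then there is an $\omega$-psh function $\Phi$ on $X$ with $\Phi|_V=\varphi$ such that:*

1. *$\Phi\le C$ on $X$, and $\Phi=C$ outside $N$;*
2. *$\Phi$ is smooth and strictly $\omega$-psh on $X\setminus V$;*
3. *$\Phi$ is a decreasing limit of smooth strictly $\omega$-psh functions on $X$;*
4. *if $e^\varphi$ is continuous, so is $e^\Phi$.*

This solves the extension problem in full. Applying it to $(1-\varepsilon)\omega$ gives the following statement, in which currents are restricted through their potentials.

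**Corollary 1.** *Let $(X,\omega)$ be a connected compact Kähler manifold, $V\subsetneq X$ any analytic subset, and $0\le\varepsilon<1$. Let $T=\omega|_V+dd^c\varphi$ satisfy $T\geq\varepsilon\omega|_V$, in the sense that $\varphi$ is $(1-\varepsilon)\omega$-psh. Then $T$ is the restriction of a closed current $\tilde T\in[\omega]$ with $\tilde T\ge\varepsilon\omega$. One can take $\tilde T$ to be a smooth Kähler form on $X\setminus V$, equal to $\omega$ outside a prescribed neighborhood of $V$.*

Thus the theorem of [CT] needs neither analytic singularities nor smoothness of $V$. It also holds for currents that are merely positive, and no positivity is lost in the extension. Taking $V=X$ in Theorem A gives:

**Corollary 2.** *On a compact complex space with a Hermitian form $\omega$, every $\omega$-psh function is a decreasing limit of smooth strictly $\omega$-psh functions.*

For classes that are not Kähler there are obstructions to extension. For Kähler currents we determine them exactly.

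**Theorem B.** *Let $X$ be a connected compact complex manifold, $\theta$ a smooth real $(1,1)$-form, $V$ an analytic subset, and $\varphi\not\equiv-\infty$ a $\theta$-psh function on $V$. Consider the condition*
$$\varphi\le\Psi|_V\quad\text{for some strictly $\theta$-psh function $\Psi$ on $X$.}\tag{$*$}$$

*(a) If $(*)$ holds, then $\varphi$ has a $\theta$-psh extension to $X$.*

*(b) The function $\varphi$ has a strictly $\theta$-psh extension if and only if it is strictly $\theta$-psh and satisfies $(*)$.*

*(c) Suppose that $X$ is Kähler, $\theta$ is closed with nef and big class $\alpha$, and $V$ is a connected submanifold. Then $(*)$ holds if and only if $\varphi$ has positive Lelong number at every point of $V\cap E_{nK}(\alpha)$.*

Here the non-Kähler locus $E_{nK}(\alpha)$ is the set of points at which every Kähler current in $\alpha$ has positive Lelong number.

**Theorem C.** *Let $X$ be a complex space with a smooth psh exhaustion function. Let $\theta$ be a Hermitian form or, more generally, a smooth real $(1,1)$-form admitting a smooth strictly $\theta$-psh function. Then every $\theta$-psh function on an analytic subset $V$ extends to a $\theta$-psh function on $X$ that is smooth and strictly $\theta$-psh off $V$.*

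For $X$ Stein and $\theta=0$, this recovers the classical extension theorem going back to Sadullaev and Colţoiu (see [CGZ1]).

### Method

There are two main steps.

First, local regularizations of a bounded quasi-psh function need not be uniformly close on overlaps, which prevents gluing them. We show that suitable *averages* of them are uniformly close. This is an explicit instance of Mazur's lemma, and it is insensitive to the singularities of the space.

Second, a global strictly $\omega$-psh function lying above $\varphi$ can be *lowered* near $V$ to a better approximation of $\varphi$. Iterating gives a decreasing sequence on $X$. Decreasing limits commute with restriction to $V$, so no uniform estimates are needed.

The gluing technique is Richberg's [R], in the form given by Demailly [D2]. Truncating and then gluing local regularizations is the scheme of [BK]. Gluing against a function with poles along $V$ is used in [DP], [CGZ1] and [CT].

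## 2. Preliminaries

A *chart* of a complex space $X$ embeds an open subset of $X$ as an analytic subset of an open set in some $\mathbb C^n$. Smooth functions and forms are, locally, restrictions of smooth ones in a chart. A *Hermitian form* is locally the restriction of a positive definite $(1,1)$-form. We fix a Hermitian form $\omega$ on $X$.

Inequalities between real $(1,1)$-forms are understood after pullback by every holomorphic disc $\gamma:\Delta\to X$. Near a compact set, any smooth real $(1,1)$-form lies between $-A\omega$ and $A\omega$ for some $A$.

Let $\theta$ be a smooth real $(1,1)$-form. An upper semicontinuous (usc) function $u:X\to[-\infty,\infty)$ is **$\theta$-psh** if, for every holomorphic disc $\gamma$, the function $u\circ\gamma+p$ is subharmonic or identically $-\infty$, where $dd^cp=\gamma^*\theta$. We allow $u\equiv-\infty$ on components. On a manifold this is the usual notion.

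The function $u$ is **strictly $\theta$-psh** if it is locally $(\theta-c\omega)$-psh for some $c>0$. On a relatively compact set, one $c$ suffices.

The class of $\theta$-psh functions is defined by a local condition and grows with $\theta$. It is stable under finite maxima, decreasing limits and restriction to analytic subsets. If $u$ is $\theta$-psh, $u'$ is $\theta'$-psh and $a,a'>0$, then $au+a'u'$ is $(a\theta+a'\theta')$-psh.

The following theorem shows that, when $\theta$ has local potentials, our definition agrees with the usual definition by local ambient extensions.

**Theorem (Fornæss–Narasimhan [FN, Theorem 5.3.1]).** *A usc function on a complex space whose pullback by every holomorphic disc is subharmonic or identically $-\infty$ is locally, in a chart, the restriction of a psh function.*

Any chart may be used, because the components of one local embedding extend holomorphically to the ambient space of any other.

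### Regularized maxima

Fix an even smooth probability density $\kappa$ supported in $[-1,1]$. For $\tau>0$ put
$$M_\tau(t_1,\dots,t_p)=\int_{\mathbb R^p}\max_i(t_i+\tau s_i)\prod_i\kappa(s_i)\,ds .$$
This function is smooth, symmetric, convex and nondecreasing in each variable. It has the following properties (see [D2, I.5.18]):

* $\max_i t_i\le M_\tau(t_1,\dots,t_p)\le\max_i t_i+\tau$, and $M_\tau(t_1)=t_1$;
* $M_\tau(t_1+s,\dots,t_p+s)=M_\tau(t_1,\dots,t_p)+s$;
* an entry $t_i$ can be deleted if $t_i\le t_j-2\tau$ for some $j\ne i$.

It extends continuously to $[-\infty,\infty)^p$. Testing on discs shows that $M_\tau$ of $\theta$-psh functions is $\theta$-psh.

**Lemma 1 (gluing).** *Let $U_1,\dots,U_p\subset X$ be open, and let $\chi_i:X\to[0,1]$ be smooth with compact support in $U_i$. Let $W$ be an open set at each point of which some $\chi_j$ equals $1$. Suppose that $b>0$ and that the functions $u_i:U_i\to[-\infty,\infty)$ satisfy*
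$$u_i\le u_j+b/2\quad\text{on }W\cap U_i\cap U_j\quad\text{for all }i,j.$$
*For $x\in W$ define*
$$u(x)=M_{b/4}\big(u_i(x)+b\chi_i(x)\ :\ i\text{ such that }x\in U_i\big).$$
*Then near each point of $W$, the function $u$ is $M_{b/4}$ of a fixed subfamily of the functions $u_i+b\chi_i$.*

*Proof.* Fix $x_0\in W$ and let $I=\{i:x_0\in\operatorname{supp}\chi_i\}$. For $x$ near $x_0$ we have $x\in U_i$ for $i\in I$, and $\chi_i(x)=0$ for $i\notin I$. Choose $j$ with $\chi_j(x)=1$, so that $j\in I$. If $i\notin I$ and $x\in U_i$, then
$$u_i(x)+b\chi_i(x)=u_i(x)\le u_j(x)+b\chi_j(x)-b/2.$$
Hence all entries with $i\notin I$ can be deleted. ∎

The next lemma is standard on manifolds [DP, Lemma 2.1].

**Lemma 2.** *Let $V\subset X$ be analytic and $L\subset X$ compact. On a neighborhood of $L$ there is a continuous function $\psi$ with values in $[-\infty,0]$ that equals $-\infty$ on $V$, is finite and smooth off $V$, and is $A\omega$-psh for some $A>0$.*

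*Proof.* Choose finitely many open sets $U_i'\Subset U_i\Subset U_i^+$ such that the $U_i'$ cover $L$ and the ideal sheaf of $V$ is generated on $U_i^+$ by finitely many functions $f_{i,a}$. Put $u_i=\log\sum_a|f_{i,a}|^2$.

Each system of generators is locally a holomorphic combination of any other. By compactness there is $b>0$ with $u_i\le u_j+b/2$ on $\overline U_i\cap\overline U_j$ for all $i,j$. Apply Lemma 1 on $W=\bigcup U_i'$, with cutoffs $\chi_i$ equal to $1$ on $U_i'$. The resulting function is bounded above, and it is $A\omega$-psh as soon as $b\,dd^c\chi_i\ge-A\omega$ for all $i$. Subtract a constant. ∎

## 3. Approximation in a neighborhood of $V$

We use the following form of Dini's argument.

**(D)** If continuous functions $w_n$ on a compact set decrease to a limit that is everywhere smaller than a continuous function $h$, then $w_n<h$ for all large $n$.

Indeed, the open sets $\{w_n<h\}$ increase and cover the compact set.

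**Lemma 3 (averaging).** *Let $L_1,\dots,L_p\subset X$ be compact, and let $F$ be a bounded function on their union. Suppose that, for each $i$, the functions $u_{i,n}\in C^0(L_i)$ decrease pointwise to $F|_{L_i}$. Given $\epsilon>0$ and an index $n_1$, there are $m\geq1$ and indices $n_1<n_2<\dots<n_m$ such that the averages*
$$u_i=\frac1m\sum_{r=1}^m u_{i,n_r}$$
*satisfy $|u_i-u_j|<\epsilon$ on $L_i\cap L_j$ for all $i,j$.*

*Proof.* Given $n_r$, we have $F<u_{j,n_r}+\epsilon/2$ on $L_j$. By (D) we can choose $n_{r+1}>n_r$ such that
$$u_{i,n_{r+1}}<u_{j,n_r}+\epsilon/2\quad\text{on }L_i\cap L_j\quad\text{for all }i,j.$$
Let $B=\max_i\sup_{L_i}u_{i,n_1}-\inf F$, which is finite. On $L_i\cap L_j$,
$$m(u_i-u_j)=\big(u_{i,n_1}-u_{j,n_m}\big)+\sum_{r=1}^{m-1}\big(u_{i,n_{r+1}}-u_{j,n_r}\big)\le B+\frac{m\epsilon}2 .$$
Take $m>2B/\epsilon$, and use the symmetry in $i$ and $j$. ∎

To prove the three theorems together, we work with the following data. Here $X$ is any complex space, $V$ is an analytic subset, and $\theta$ is a smooth real $(1,1)$-form.

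**(H1)** The function $\rho:X\to[-\infty,\infty)$ is continuous, strictly $\theta$-psh, and smooth outside the closed set $P=\{\rho=-\infty\}$.

**(H2)** The function $f:V\to[-\infty,\infty)$ is usc, $f=-\infty$ on $V\cap P$, and $\varphi:=\rho+f$ is $\theta$-psh on $V$.

For Theorem A the data are simply $\theta=\omega$, $\rho=0$, $P=\emptyset$ and $f=\varphi$.

Call a function $g$ on an open subset of $X$ **admissible** if it is real-valued and continuous, it is smooth off $P$, and $\rho+g$ is strictly $\theta$-psh. Constants are admissible.

**Proposition 4.** *Assume (H1) and (H2). Let $K\subset V$ be compact, and let $h\in C^0(K)$ satisfy $f<h$ on $K$. Then there is an admissible function $u$ on a neighborhood of $K$ in $X$ such that $f<u<h$ on $K$.*

*Proof.* We may assume $K\neq\emptyset$. Replacing $X$ by a neighborhood of $K$, we may also assume that $\rho$ is $(\theta-c\omega)$-psh for some $c>0$.

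*Step 1: truncation and gain of positivity.* Choose a real number $\mu<\min_Kh$ and put $f'=\max(f,\mu)$. On $K$, the function $f'$ is bounded, usc and smaller than $h$. Choose $a>0$ with $f'+5a<h$ on $K$. Then choose $t\in(0,1)$ with $t|f'|\le a$ on $K$. Set
$$F=(1-t)f'+2a,\qquad \eta=tc/4 .$$
On $K$ we have $f'+a\le F\le f'+3a$, and therefore
$$f<F<h-2a\quad\text{on }K.\tag{1}$$
Moreover
$$\rho+F=(1-t)\max(\varphi,\rho+\mu)+t\rho+2a$$
is $(\theta-4\eta\omega)$-psh on $V$.

*Step 2: local approximation.* We claim that every $x\in K$ has a neighborhood $U^+$ in $X$ carrying real continuous functions $u_n$, smooth off $P$, such that
$$\rho+u_n\ \text{is $(\theta-2\eta\omega)$-psh on }U^+,\qquad u_n\downarrow F\ \text{on }V\cap U^+.\tag{2}$$

Suppose first that $x\in P$. By (H2), $f<\mu$ near $x$ in $V$, so $F$ is constant there. Take every $u_n$ equal to this constant. Then (2) holds because $2\eta\le c$.

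Now suppose that $x\notin P$. Take a chart of $X$ centered at $x$ and disjoint from $P$, in which $\theta$ and $\omega$ are restrictions of forms $\tilde\theta$ and $\tilde\omega>0$. Let $q$ be a real quadratic polynomial with $dd^cq=\tilde\theta(0)-3\eta\tilde\omega(0)$. After shrinking the chart,
$$\tilde\theta-4\eta\tilde\omega\le dd^cq\le\tilde\theta-2\eta\tilde\omega .$$
By the first inequality, $\rho+F+q$ is psh on $V$ near $x$. By the Fornæss–Narasimhan theorem, it is the restriction of a psh function $v$ on a ball about $0$. Note that $v(0)$ is finite. On a smaller ball, convolution gives smooth psh functions $v_n$ decreasing pointwise to $v$. Put
$$u_n=(v_n-q)|_X-\rho .$$
The second inequality gives (2), and the claim follows.

*Step 3: averaging.* Choose finitely many open sets $U_i'\Subset U_i\Subset U_i^+$ such that the $U_i'$ cover $K$ and each $U_i^+$ carries a sequence $u_{i,n}$ as in (2). Choose smooth cutoffs $\chi_i:X\to[0,1]$, compactly supported in $U_i$ and equal to $1$ on $U_i'$. Fix $b\in(0,a)$ so small that
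$$b\,dd^c\chi_i\ge-\eta\omega\quad\text{for all }i.$$

Let $L_i=K\cap\overline U_i$. By (1) and (D), there is $n_1$ with $u_{i,n_1}<h-2a$ on $L_i$ for all $i$. Apply Lemma 3 with $\epsilon=b/2$. The resulting averages $u_i$ are defined and continuous on all of $U_i^+$, they are smooth off $P$, and $\rho+u_i$ is $(\theta-2\eta\omega)$-psh. Furthermore,
$$F\le u_i<h-2a\ \text{ on }L_i,\qquad |u_i-u_j|<b/2\ \text{ on }L_i\cap L_j.\tag{3}$$

*Step 4: gluing.* The set
$$W=\Big(\bigcup_iU_i'\Big)\setminus\bigcup_{i,j}\big\{x\in\overline U_i\cap\overline U_j:\ |u_i(x)-u_j(x)|\ge b/2\big\}$$
is open in $X$, and it contains $K$ by (3). Let $u$ be the function on $W$ given by Lemma 1. It is continuous, and smooth off $P$.

Locally, $\rho+u$ is a regularized maximum of functions $\rho+u_i+b\chi_i$, each of which is $(\theta-\eta\omega)$-psh. Hence $u$ is admissible. Finally, (1) and (3) give
$$f<F\le u<h-2a+b+b/4<h\quad\text{on }K.\qquad∎$$

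## 4. Lowering, and the proof of Theorem A

We keep (H1) and (H2). Fix a usc function $\ell:X\to[-\infty,\infty)$ with $\ell|_V=f$. One possible choice is $\ell=-\infty$ off $V$. Other choices are needed only for part 4 of Theorem A.

**Proposition 5 (lowering).** *Let $\Omega\Subset X$ be open, and let $g$ be admissible on $X$ with $g>\ell$ on $\overline\Omega$. Let $h\in C^0(V)$ satisfy $h>f$, and let $N$ be an open neighborhood of $V$. Then there is an admissible function $g'$ on $\Omega$ such that*
$$\ell<g'\le g\ \text{ on }\Omega,\qquad g'<h\ \text{ on }V\cap\Omega,\qquad g'=g\ \text{ on }\Omega\setminus N.$$

*Proof.* Let $K=V\cap\overline\Omega$. If $K$ is empty, take $g'=g$. Otherwise, Proposition 4 gives an admissible function $u$ near $K$ with $f<u<\min(g,h)$ on $K$.

Choose $\tau>0$ with $u<g-2\tau$ on $K$. Since $\ell$ is usc and $u,g$ are continuous, there is an open neighborhood $W\subset N$ of $K$ on which $u$ is defined and
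$$\ell<u<g-2\tau.\tag{4}$$

Take $\psi$ from Lemma 2 with $L=\overline\Omega$. Take a smooth function $\chi:X\to[0,1]$, compactly supported in $W$ and equal to $1$ near $K$. Near each point of $\overline\Omega$, the function $\chi\psi$ either equals $\psi$ or is smooth. By compactness it is $A\omega$-psh on $\Omega$ for some $A>0$.

Also, $\rho+g$ is $(\theta-c\omega)$-psh on $\Omega$ for some $c>0$. Fix $0<\delta<c/A$. Then $\rho+g+\delta\chi\psi$ is strictly $\theta$-psh on $\Omega$. Define
$$g'=\begin{cases}M_\tau(u,\ g+\delta\chi\psi)&\text{on }\Omega\cap W,\\ g&\text{on }\Omega\setminus\operatorname{supp}\chi.\end{cases}$$
These two open sets cover $\Omega$. The definitions agree on the overlap, because $M_\tau(u,g)=g$ by (4). On each of the two sets, $\rho+g'$ is strictly $\theta$-psh.

The function $\chi\psi$ tends to $-\infty$ at every point of $V\cap\Omega$. So $g'=u$ in a neighborhood of $V\cap\Omega$, and in particular $g'<h$ on $V\cap\Omega$. Away from $V$, the function $\chi\psi$ is smooth. Thus $g'$ is continuous on $\Omega$ and smooth off $P$, so it is admissible.

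On $\Omega\cap W$, (4) and $\psi\le0$ give
$$\ell<u\le g'\le M_\tau(u,g)=g.$$
On $\Omega\setminus W$ we have $g'=g>\ell$. Since $W\subset N$, all the assertions follow. ∎

We now fix notation for the iteration. Since $f$ is usc, there are real continuous functions $h_k>f$ on $V$, for $k\geq0$, that decrease pointwise to $f$. Given an open neighborhood $N$ of $V$, fix a metric inducing the topology of $X$ and put
$$N_k=\{x\in N:\operatorname{dist}(x,V)<2^{-k}\}.$$

**Proposition 6.** *Assume (H1) and (H2), with $X$ compact, and let $C>\sup_X\ell$ be real. There is a decreasing sequence of admissible functions $g_k$ on $X$, with $\ell<g_k\le C$, that equals $C$ outside $N$ and is locally eventually constant in $k$ on $X\setminus V$. Moreover*
$$\Phi=\lim_k(\rho+g_k)$$
*is $\theta$-psh on $X$, and $\Phi|_V=\varphi$.*

*Proof.* Start with $g_0=C$. Obtain $g_{k+1}$ from $g_k$ by Proposition 5, applied with $\Omega=X$, the function $h_k$ and the neighborhood $N_k$.

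Each point outside $V$ has a neighborhood that misses $N_k$ for all large $k$, so the sequence stabilizes there. The function $\Phi$ is a decreasing limit of $\theta$-psh functions, so it is $\theta$-psh. On $V$ we have $f<g_{k+1}<h_k$. Hence $g_k\to f$ at every point of $V$, and $\Phi|_V=\rho+f=\varphi$. ∎

**Proof of Theorem A.** Take $\theta=\omega$, $\rho=0$ and $f=\varphi$. The admissible functions are then exactly the smooth strictly $\omega$-psh functions. Proposition 6, with $\ell=-\infty$ off $V$, gives an extension satisfying 1, 2 and 3.

If $e^\varphi$ is continuous, choose $\ell$ differently. By Tietze's theorem, extend $e^\varphi$ to a continuous function $X\to[0,\max_Ve^\varphi]$, and let $\ell$ be its logarithm. Then $\sup_X\ell<C$, and Proposition 6 gives an extension satisfying 1, 2, 3 and $\Phi\ge\ell$. For $x\in V$,
$$\liminf_{y\to x}e^{\Phi(y)}\ge e^{\ell(x)}=e^{\Phi(x)}.$$
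Since $e^\Phi$ is usc, it is continuous at $x$. Off $V$ it is smooth. This proves 4. ∎

## 5. Proof of Theorem B

Say that a function *has logarithmic poles* if it is smooth outside its $-\infty$ set and is locally of the form $\lambda\log\sum_a|G_a|^2+O(1)$, with $\lambda>0$ and finitely many holomorphic functions $G_a$. Such a function is continuous as a map to $[-\infty,\infty)$.

We use three published results.

* **Demailly** ([D1]; see also [DP, Theorem 3.2]). Let $\Psi\not\equiv-\infty$ be quasi-psh on a connected compact Hermitian manifold, with $dd^c\Psi\ge\beta$ for a continuous real $(1,1)$-form $\beta$. For every $\epsilon>0$ there is a quasi-psh function $\rho_0\ge\Psi$ with logarithmic poles and $dd^c\rho_0\ge\beta-\epsilon\omega$.
* **Boucksom** [B, Theorem 3.17]. A big class $\alpha$ contains a Kähler current whose potential has logarithmic poles exactly along $E_{nK}(\alpha)$.
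* **Siu** [S]. For a quasi-psh function on a manifold and $c>0$, the set where the Lelong number is at least $c$ is analytic.

**Proof of (a).** By $(*)$ and Demailly's theorem, there is a function $\rho_0$ with logarithmic poles such that $\varphi\le\rho_0|_V$ and $\theta+dd^c\rho_0\ge c\omega$ for some $c>0$. For $s\in(0,1)$ close to $1$,
$$\theta+dd^c(s\rho_0)\ge sc\,\omega+(1-s)\theta\ge\tfrac c2\,\omega.$$
So $\rho=s\rho_0$ satisfies (H1).

Put $f=\varphi-\rho$ on $V\setminus P$, and $f=-\infty$ on $V\cap P$. Then $f$ is usc on $V\setminus P$. It is also usc at points of $V\cap P$, because $f\le(1-s)\rho_0$. The identity $\varphi=\rho+f$ holds on all of $V$, both sides being $-\infty$ on $V\cap P$. Thus (H2) holds, and Proposition 6 gives the extension.

**Proof of (b).** Necessity is clear: take $\Psi$ to be the extension. Conversely, choose $\epsilon>0$ so small that $\varphi$ is $(\theta-\epsilon\omega)$-psh and $\Psi$ is strictly $(\theta-\epsilon\omega)$-psh. Apply (a) to the form $\theta-\epsilon\omega$.

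**Proof of (c).** Let $Z=V\cap E_{nK}(\alpha)$. Normalize Lelong numbers $\nu$ so that $\nu(\log|z|,0)=1$. If $(*)$ holds, then $\nu(\varphi,x)\ge\nu(\Psi,x)>0$ for all $x\in Z$.

Conversely, suppose that $\nu(\varphi,\cdot)>0$ on $Z$. Then $Z\ne V$, because $\varphi\not\equiv-\infty$. Let $\rho_0$ be the potential given by Boucksom's theorem, with $\theta+dd^c\rho_0\ge c\omega$. If $Z$ is empty, then $\rho_0$ is bounded on $V$, and $(*)$ holds with $\Psi=\rho_0+\text{const}$. So assume $Z\neq\emptyset$.

Each of the finitely many irreducible components of $Z$ is covered by the analytic sets $\{\nu(\varphi,\cdot)\ge1/j\}$. By Baire's theorem, it lies in one of them. Hence $\nu(\varphi,\cdot)\ge c_1$ on $Z$ for some $c_1>0$.

Let $d$ be the distance to $Z$ in $V$, scaled so that $d\le1$. We claim that there are constants $B,C_1>0$ with
$$\varphi\le c_1\log d+C_1,\qquad \rho_0|_V\ge B\log d-C_1.\tag{5}$$
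The second inequality is the Łojasiewicz inequality for the functions $G_a|_V$, whose common zero set is locally $Z$.

For the first, use finitely many coordinate charts of $V$. There are constants $r_0,A,C_2$ such that each $z\in Z$ is the center of a ball of radius $r_0$, in one of these charts, on which $\varphi(w)+A|w-z|^2$ is psh and at most $C_2$. The supremum of this function over $|w-z|\le r$ is convex in $\log r$, and its slope at $-\infty$ is $\nu(\varphi,z)\ge c_1$. Therefore
$$\varphi(w)\le C_2+c_1\log(|w-z|/r_0)$$
on the ball. Taking $z$ to be a point of $Z$ nearest to $w$ proves the first inequality near $Z$. Away from $Z$ it holds because $\varphi$ is bounded above.

Choose $t\in(0,1)$ with $tB\le c_1$. By (5), $\varphi\le t\rho_0|_V+O(1)$. Since $\alpha$ is nef, there is a smooth function $v$ on $X$ with $\theta+dd^cv\ge-\frac{tc}2\omega$. The function
$$\Psi=t\rho_0+(1-t)v+C_3$$
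satisfies $\theta+dd^c\Psi\ge\frac{tc}2\omega$, and it dominates $\varphi$ on $V$ when $C_3$ is large. ∎

**Remark.** The word "strictly" cannot be removed from $(*)$, as the following standard type of example shows. Let $\pi:X\to\mathbb P^2$ be the blow-up at the node of a nodal cubic, with exceptional curve $E$. Let $V$ be the strict transform of the cubic, and let $\theta=\pi^*\omega_{FS}$. Then $\theta|_V$ is a Kähler form, so there is a smooth strictly $\theta$-psh function $\varphi\le0$ on $V$ with different values at the two points of $V\cap E$. It is dominated by the $\theta$-psh function $0$. It does not extend, because every $\theta$-psh function on $X$ is constant on $E$.

## 6. Proof of Theorem C

Let $\sigma$ be a smooth psh exhaustion, $\rho$ a smooth strictly $\theta$-psh function, and $\varphi$ a $\theta$-psh function on $V$. Then (H1) and (H2) hold with $P=\emptyset$ and $f=\varphi-\rho$. Let $\ell=f$ on $V$ and $\ell=-\infty$ elsewhere. Take $h_k$ and $N_k$ as in §4, with $N=X$.

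We construct admissible functions $g_k$ on $X$ with $g_k>\ell$ on $\{\sigma\le k+3\}$. Let $g_0$ be a large constant. Given $g_k$, apply Proposition 5 on $\Omega=\{\sigma<k+3\}$, with $h_k$ and $N_k$, to obtain $g'$.

For $B>0$ the function $s=B(\sigma-k-1)$ is admissible. Choose $B$ so large that
$$\begin{aligned}
s&\le g'-2&&\text{on }\{\sigma\le k\},\\
s&\ge g'+2&&\text{on }\{k+2\le\sigma<k+3\},\\
s&>\ell&&\text{on }\{k+2\le\sigma\le k+4\}.
\end{aligned}$$
This is possible because $g'$ is bounded on the first set, $g'\le g_k$ is bounded above on the second, and $\ell$ is bounded above on the third. Define
$$g_{k+1}=\begin{cases}M_1(g',s)&\text{on }\{\sigma<k+3\},\\ s&\text{on }\{\sigma>k+2\}.\end{cases}$$
The definitions agree on the overlap. The function $g_{k+1}$ is admissible and exceeds $\ell$ on $\{\sigma\le k+4\}$, so the induction continues.

On $\{\sigma\le k\}$ we have $g_{k+1}=g'$. Within this set, therefore,
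$$g_{k+1}\le g_k,\qquad f<g_{k+1}<h_k\ \text{ on }V,\qquad g_{k+1}=g_k\ \text{ off }N_k.$$
So the sequence $(g_k)$ is eventually decreasing on each relatively compact open set, it converges to $f$ on $V$, and it stabilizes locally on $X\setminus V$. The function $\Phi=\rho+\lim_k g_k$ is the required extension. ∎

**Remark.** The exhaustion hypothesis cannot simply be dropped. Take $X=\mathbb C^2\setminus\{0\}$, $\theta=dd^c|z|^2$, $V=X\cap\{z_2=0\}$ and $\varphi=-\log|z_1|$. For any $\theta$-psh function $\Phi$ on $X$, the maximum principle on the discs $\{z_1=a,\ |z_2|\le1\}$ bounds $\Phi(a,0)$ from above as $a\to0$. Hence $\varphi$ does not extend.
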